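\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hmarginratio=1:1,top=32mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Fundamental groups of unirational varieties]{Fundamental groups of unirational varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

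\begin{abstract}
We show that a finite group is the fundamental group of a smooth projective unirational variety
over an algebraically closed field of characteristic $p>0$ if and only if its order is prime to $p$.
The necessity of this condition is a theorem of Ekedahl.
We construct the required varieties from the Jacobians of the curves $x^p-x=y^{\ell}$, parametrise them
by additive polynomials, and bound their dimension independently of $p$.
We also show that the $p$-groups are the only finite groups with a fixed point on every smooth projective
unirational variety on which they act, and we extend the construction to arbitrary ground fields of characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine which groups occur as the fundamental group of a smooth projective unirational
variety in characteristic $p>0$. Serre \cite{Ser59} proved that such a group is finite, and that in
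characteristic zero it is trivial. Shioda \cite{Shi74,Shi77a} discovered that in characteristic $p$ it need
not be trivial: the Godeaux surface, which has fundamental group $\Z/5$, is unirational when $p\not\equiv 0,1 \pmod 5$.
Crew \cite{Cre84}, for surfaces, and Ekedahl \cite{Eke83}, in all dimensions, showed that the order
of the group is prime to $p$. Chambert-Loir \cite{CL03,CL04} extended this to rationally chain connected varieties.
We prove that there is no other restriction: \emph{every finite group $G$ of order prime to $p$ is the fundamental
group of a smooth projective unirational variety} (Theorem~\ref{main_thm}). The variety can be chosen of dimension less than $|G|^3/2$.
The same construction shows that a finite group has a fixed point on every smooth projective unirational variety
on which it acts if and only if it is a $p$-group (Corollary~\ref{fixed_cor}).

Without the requirement of unirationality, every finite group is realised by a quotient of a complete intersection \cite{Ser58}.
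Shioda's example is of this kind. More generally, for a prime $\ell\geq 5$ different from $p$, the group $\Z/\ell$ acts freely on the
Fermat surface of degree $\ell$. However, Shioda and Katsura \cite{SK79} proved that this surface is unirational
only when $-1$ is a power of $p$ modulo $\ell$. We know of no earlier example in which the order of the
fundamental group is divisible by a prime failing this condition, such as $\ell=7$ for $p=2$, or $\ell=3$ for $p=7$.
We treat all primes $\ell\neq p$ at once by using quotients of abelian varieties in place of complete intersections.
For recent work on the complementary question of which simply connected surfaces are unirational, see \cite{Chu25} and \cite{Zou26}.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A \emph{variety} is an integral separated scheme of
finite type over $k$, and a \emph{point} is a $k$-point. A variety $X$ is \emph{unirational} if its function field $k(X)$ embeds over $k$ in
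a rational function field $k(t_1,\ldots,t_N)$; no separability is assumed. This is essential, since a smooth projective
separably rationally connected variety is simply connected, by a result of Koll\'ar based on \cite{dJS03} (see \cite{Deb03}).
A product of unirational varieties is unirational, and so is any variety dominated by a unirational variety.
A projective unirational variety is rationally chain connected.
We write $\pi_1(X)$ for the \'etale fundamental group and omit base points.
If a finite group $G$ acts on a projective variety $X$ and all point stabilisers are trivial, we call the action \emph{free};
in this case $X\to X/G$ is a finite \'etale Galois cover with group $G$.
Our general references are \cite{SGA1} for fundamental groups, \cite{Mum70} for abelian varieties and \cite{Kol96} for rational connectedness.

Section~\ref{curve_sec} contains the parametrisation on which everything else depends.
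In Section~\ref{ab_sec} we transfer it from curves to abelian varieties of small dimension.
Section~\ref{cyclic_sec} constructs free actions of groups of prime order, and Section~\ref{group_sec} passes to arbitrary finite groups.
In Section~\ref{field_sec} we remove the assumption that the ground field is algebraically closed.

\section{Products of Artin--Schreier Curves}\label{curve_sec}

Let $m>1$ be an integer prime to $p$ and let $C_m$ denote the smooth projective curve with affine equation
$$x^p-x=y^m.$$
Choose a primitive $m^{\rm th}$ root of unity $\omega\in k$ and define an automorphism of $C_m$ by $\zeta(x,y)=(x,\omega y)$.
The map $x:C_m\to\PP^1$ is the quotient by $\gen{\zeta}$. It is totally ramified over the $p+1$ points of $\PP^1(\F_p)$ and
unramified elsewhere. Hence $C_m$ has genus $(p-1)(m-1)/2$ and a single point at infinity, $P_\infty$, which is fixed by $\zeta$.
We let $\zeta$ act diagonally on the $n$-fold product $C_m^n$.

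\begin{prop}\label{curve_prop}
The variety $C_m^n/\gen{\zeta}$ is unirational for every $n\geq 1$.
\end{prop}

The proof uses a simultaneous solution of Artin--Schreier equations by additive polynomials.

\begin{lem}\label{add_lem}
Suppose $K$ is a field of characteristic $p$ and $a_1,\ldots,a_n$ are $p^n$-th powers in $K$.
Then there are polynomials $S,X_1,\ldots,X_n\in K[t]$, with $S$ non-constant, such that
$$X_i^p-X_i=a_iS\qquad\text{for } i=1,\ldots,n.$$
\end{lem}

\begin{proof}
For $0\leq j\leq n$, let $c_{ij}\in K$ be the $p^j$-th root of $a_i$. The $n$ linear equations
$$\sum_{j=0}^n c_{ij}b_j=0,\qquad i=1,\ldots,n,$$
have a non-zero solution $(b_0,\ldots,b_n)\in K^{n+1}$. Define
$$S:=\sum_{j=0}^n(b_jt)^{p^j}\qquad\text{and}\qquad X_i:=\sum_{j=1}^n\sum_{r=0}^{j-1}(c_{ij}b_jt)^{p^r}.$$
Then $S$ is non-constant. In $X_i^p-X_i$ the sums over $r$ telescope, giving
$$X_i^p-X_i=\sum_{j=0}^n\left((c_{ij}b_jt)^{p^j}-c_{ij}b_jt\right)=a_iS-t\sum_{j=0}^nc_{ij}b_j=a_iS,$$
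as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curve_prop}]
The function field of $C_m^n$ is the field of fractions of the domain
$$R:=k[x_1,y_1,\ldots,x_n,y_n]/(x_i^p-x_i-y_i^m\mid i=1,\ldots,n).$$
Consider the subfield $L:=k(x_1,\ldots,x_n,y_2/y_1,\ldots,y_n/y_1)$. It is fixed pointwise by $\zeta$, which has order $m$.
Since $k(C_m^n)=L(y_1)$ and $y_1^m\in L$, we have $[k(C_m^n):L]\leq m$. Therefore $L$ is the function field of $C_m^n/\gen{\zeta}$.

Let $K:=k(w_1,\ldots,w_n)$ be a rational function field. Put $z_i:=w_i^{p^n}$ and apply Lemma~\ref{add_lem} with $a_i=z_i^m$.
Choose $\eta$ in an algebraic closure of $K(t)$ with $\eta^m=S$. Since $X_i^p-X_i=(z_i\eta)^m$, there is a $k$-algebra homomorphism
$$\psi:R\longrightarrow K(t,\eta),\qquad \psi(x_i)=X_i,\qquad \psi(y_i)=z_i\eta.$$
As $S$ is non-constant, $\eta$ is transcendental over $K$, and so $z_1\eta,\ldots,z_n\eta$ are algebraically independent over $k$.
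Thus $\ker(\psi)\cap k[y_1,\ldots,y_n]=0$. The domain $R$ is integral over $k[y_1,\ldots,y_n]$, so $\ker(\psi)=0$ and
$\psi$ extends to $k(C_m^n)$. Finally, $\psi(x_i)=X_i$ and $\psi(y_i/y_1)=z_i/z_1$ lie in $K(t)$.
Hence $\psi$ embeds $L$ in $k(w_1,\ldots,w_n,t)$.
\end{proof}

\begin{rem}
Once the ratios $y_i/y_1$ are fixed, the equations $x_i^p-x_i=(y_i/y_1)^m(x_1^p-x_1)$ define a one-dimensional subgroup of $\mathbb{G}_a^n$.
Lemma~\ref{add_lem} makes explicit, for this group, the classical fact that a form of $\mathbb{G}_a$ is split by a purely inseparable
extension; see \cite{Rus70}. Quotients of products by a diagonal cyclic group are also the basic tool in the work of
Shioda and Katsura \cite{SK79} on Fermat varieties.
\end{rem}

\section{Quotients of Abelian Varieties}\label{ab_sec}

In this section and the next, $\ell$ is a prime different from $p$.

\begin{defn}
An \textbf{$\ell$-pair} $(B,\zeta)$ consists of a non-zero abelian variety $B$ and an endomorphism $\zeta\in\End(B)$ satisfying
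$1+\zeta+\cdots+\zeta^{\ell-1}=0$.
\end{defn}

\begin{lem}\label{pair_lem}
Suppose $(B,\zeta)$ is an $\ell$-pair. Then
\begin{itemize}
\item[(i)] $\zeta$ is an automorphism of order $\ell$ and $1-\zeta$ is surjective;
\item[(ii)] the fixed points of $\zeta$ form a non-zero subgroup of the finite group $B[\ell]$;
\item[(iii)] at each fixed point, the differential of $\zeta$ does not have $1$ as an eigenvalue.
\end{itemize}
\end{lem}

\begin{proof}
Multiplying the defining relation by $\zeta-1$ gives $\zeta^\ell=1$. If $\zeta b=b$, then the relation gives $\ell b=0$.
Thus $1-\zeta$ has finite kernel, which proves (i).
The group $B[\ell]$ has order $\ell^{2\dim B}$, so counting orbits shows that the number of fixed points of $\zeta$ is divisible by $\ell$.
Since $0$ is fixed, this proves (ii). A tangent vector $v$ at $0$ which is fixed by $\zeta$ satisfies $\ell v=0$, so $v=0$.
Translation by a fixed point commutes with $\zeta$, and (iii) follows.
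\end{proof}

We call an $\ell$-pair $(B,\zeta)$ \emph{unirational} if the quotient $B^n/\gen{\zeta}$ by the diagonal action is unirational for every $n\geq 1$.
Let $J$ denote the Jacobian of $C_\ell$. Automorphisms of $C_\ell$ act on $J$ by pushing forward divisor classes, and we use the same
letter for an automorphism of $C_\ell$ and the induced automorphism of $J$.

\begin{prop}\label{jac_prop}
The pair $(J,\zeta)$ is a unirational $\ell$-pair.
\end{prop}

\begin{proof}
The dimension of $J$ is $g=(p-1)(\ell-1)/2>0$. If $D$ is a divisor of degree zero on $C_\ell$, then
$D+\zeta D+\cdots+\zeta^{\ell-1}D$ is the pull-back of a divisor of degree zero on $C_\ell/\gen{\zeta}=\PP^1$ and is therefore principal.
Thus $(J,\zeta)$ is an $\ell$-pair. The morphism $C_\ell^g\to J$ which takes $(P_1,\ldots,P_g)$ to the class of
$P_1+\cdots+P_g-gP_\infty$ is surjective and commutes with $\zeta$. It induces a surjection
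$C_\ell^{gn}/\gen{\zeta}\to J^n/\gen{\zeta}$, and the result follows from Proposition~\ref{curve_prop}.
\end{proof}

The dimension of $J$ grows with $p$. The next result is needed only to obtain dimension bounds which are independent of $p$.

\begin{prop}\label{small_prop}
There is a unirational $\ell$-pair $(B,\zeta)$ with $\dim B=d(\ell-1)/2$, where $d$ divides both $\ell$ and $p-1$.
\end{prop}

\begin{proof}
Choose a primitive $\ell(p-1)$-th root of unity $b\in k$. Then $a:=b^\ell$ generates $\F_p^\times$, and we may take $\omega=b^{p-1}$
in the definition of $\zeta$. The formulas
$$\tau(x,y)=(x+1,y)\qquad\text{and}\qquad\sigma(x,y)=(ax,by)$$
define automorphisms of $C_\ell$ which commute with $\zeta$ and satisfy $\sigma\tau\sigma^{-1}=\tau^a$ and $\sigma^{p-1}=\zeta$.
Since $C_\ell/\gen{\tau}=\PP^1$, the argument of Proposition~\ref{jac_prop} shows that $1+\tau+\cdots+\tau^{p-1}=0$ in $\End(J)$.

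Let $\xi_\ell$ and $\xi_p$ be complex roots of unity of orders $\ell$ and $p$, and put $E:=\Q(\xi_\ell)$.
The extension $E(\xi_p)/E$ is cyclic of degree $p-1$, with Galois group generated by $\xi_p\mapsto\xi_p^a$. Form the cyclic algebra
$$D:=\bigoplus_{i=0}^{p-2}E(\xi_p)u^i,\qquad u\xi_pu^{-1}=\xi_p^a,\qquad u^{p-1}=\xi_\ell,$$
which is central simple of degree $p-1$ over $E$. The relations above give a unital homomorphism $D\to\End(J)\otimes\Q$
taking $\xi_\ell$, $\xi_p$ and $u$ to $\zeta$, $\tau$ and $\sigma$. It is injective because $D$ is simple.
Since $\xi_\ell^\ell=1$, the order $d$ of the class of $D$ in the Brauer group of $E$ divides $\ell$ (see \cite[\S 15.1]{Pie82}).
Over a number field, the index of a central simple algebra equals the order of its class \cite[\S 18.6]{Pie82}.
Hence $D$ is the algebra of $r\times r$ matrices over a division algebra, with $rd=p-1$.

The diagonal matrix units $e_1,\ldots,e_r\in D$ are conjugate orthogonal idempotents with sum $1$.
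Choose a positive integer $N$ with $Ne_1\in\End(J)$ and let $B$ be the image of $Ne_1$. Then $J$ is isogenous to $B^r$, so
$\dim B=(\dim J)/r=d(\ell-1)/2$. Since $\zeta$ is central in $D$, it preserves $B$ and commutes with the surjection $Ne_1:J\to B$.
Therefore $(B,\zeta)$ is an $\ell$-pair and $J^n/\gen{\zeta}$ maps onto $B^n/\gen{\zeta}$ for every $n$.
\end{proof}

\section{Free Actions of Cyclic Groups}\label{cyclic_sec}

The goal of this section is the following theorem.

\begin{thm}\label{cyclic_thm}
For every prime $\ell\neq p$, there is a simply connected smooth projective unirational variety $X_\ell$ with a free action of $\Z/\ell$.
It can be chosen with $\dim X_\ell\leq\ell^2(\ell-1)/2$, and with $\dim X_\ell=\ell(\ell-1)/2$ if $p\not\equiv1\pmod\ell$.
\end{thm}

We first record three known results. The first is the restriction on fundamental groups discussed in the introduction.

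\begin{thm}[Serre, Ekedahl, Chambert-Loir; see {\cite[\S 8]{CL04}}]\label{eke_thm}
If $X$ is a smooth projective rationally chain connected variety over $k$, then $\pi_1(X)$ is a finite group of order prime to $p$.
\end{thm}

The second is a special case of a result of Koll\'ar and Szab\'o \cite[Proposition~A.2]{KS00}; we recall their proof.

\begin{lem}\label{down_lem}
Suppose $\delta$ and $\varepsilon$ are automorphisms of varieties $V$ and $T$, with $T$ projective, and $f:V\dashrightarrow T$ is a rational
map with $f\delta=\varepsilon f$. If $\delta$ fixes a smooth point of $V$, then $\varepsilon$ fixes a point of $T$.
\end{lem}

\begin{proof}
We use induction on $\dim V$, the case of dimension zero being clear. Blow up the fixed point.
The exceptional divisor is a projective space on which $\delta$ acts linearly, and hence with a fixed point.
Since $T$ is projective, $f$ is defined at the generic point of this divisor. Apply the induction hypothesis to the restriction of $f$.
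\end{proof}

The third is the only case of resolution of singularities that we need.

\begin{lem}\label{res_lem}
Suppose $Z$ is a projective variety of dimension $N\geq2$ which is smooth outside a finite set $\Sigma$.
Suppose that the completed local ring at each point of $\Sigma$ is isomorphic to $k[[u_1,\ldots,u_N]]^{\gen{\delta}}$,
where $\delta$ is a diagonal matrix of order $\ell$ with no eigenvalue equal to $1$.
Then there is a smooth projective variety $\widetilde Z$ and a morphism $\widetilde Z\to Z$ which is an isomorphism over $Z\setminus\Sigma$.
\end{lem}

\begin{proof}
The quotient $W:=\Aff^N/\gen{\delta}$ is the affine toric variety of a simplicial cone, and it is smooth outside the image $o$ of the origin.
Subdividing the cone gives a smooth toric variety $\widetilde W$ and a projective morphism $\rho:\widetilde W\to W$ which is an isomorphism
over $W\setminus\{o\}$; see \cite[Theorem~11.1.9]{CLS11}, whose combinatorial proof applies over any field.
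The class group of $W$ is finite, so a multiple of any ample divisor on $\widetilde W$ is linearly equivalent to a very ample divisor $H$ supported on $\rho^{-1}(o)$.
The sections of $\mathcal O(H)$ are rational functions which are regular on $W\setminus\{o\}$ and hence, by normality, on $W$.
They form an ideal $I\subseteq k[W]$ which is the unit ideal away from $o$. Since $H$ is very ample, $\widetilde W$ is the blow-up of $I$.

An ideal of finite colength in the completion of a Noetherian local ring is the extension of a unique ideal of that ring.
Thus there is an ideal sheaf on $Z$, trivial outside $\Sigma$, whose completion at each point of $\Sigma$ is that of the corresponding ideal $I$.
Let $\widetilde Z$ be its blow-up. Blowing up commutes with flat base change, so the completed local rings of $\widetilde Z$ at points over $\Sigma$
are completed local rings of the varieties $\widetilde W$. Therefore $\widetilde Z$ is smooth.
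\end{proof}

\begin{proof}[Proof of Theorem~\ref{cyclic_thm}]
Let $(B,\zeta)$ be the pair given by Proposition~\ref{small_prop}. By Lemma~\ref{pair_lem}, there is a point $c\in B$ of order $\ell$
with $\zeta c=c$. Put $A:=B^\ell$, with the factors indexed by $j\in\Z/\ell$. Then $\dim A=d\ell(\ell-1)/2$, which satisfies the stated bounds, and $\dim A\geq\ell\geq2$.
Define automorphisms $\alpha$ and $\gamma$ of the variety $A$ by
$$\alpha\big((b_j)_j\big)=(\zeta b_j)_j\qquad\text{and}\qquad\gamma\big((b_j)_j\big)=(\zeta^jb_j+c)_j.$$
Since $\zeta c=c$, these commute and
\begin{equation}\label{act_eq}
\gamma^r\alpha^s\big((b_j)_j\big)=(\zeta^{rj+s}b_j+rc)_j.
\end{equation}
In particular $\Gamma:=\gen{\alpha,\gamma}$ is isomorphic to $(\Z/\ell)^2$.
If $r\not\equiv0\pmod\ell$, there is an index $j$ with $rj+s\equiv0\pmod\ell$. By Equation~\eqref{act_eq}, $\gamma^r\alpha^s$ acts on that factor as
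translation by $rc\neq0$. Hence no element of $\Gamma\setminus\gen{\alpha}$ has a fixed point on $A$.
It follows that $\Gamma/\gen{\alpha}\cong\Z/\ell$ acts freely on $Y:=A/\gen{\alpha}$, so the map from $Y$ to $Z:=A/\Gamma$ is \'etale.

Since $(A,\alpha)$ is an $\ell$-pair, $\alpha$ has finitely many fixed points. Let $U\subset A$ be their complement.
The group $\Gamma$ acts freely on $U$, so $U/\Gamma$ is smooth. At a point of $A\setminus U$, the stabiliser is $\gen{\alpha}$.
Its order is prime to $p$, so there are local parameters at this point which are eigenvectors for $\alpha$.
By Lemma~\ref{pair_lem}(iii), $Z$ satisfies the hypotheses of Lemma~\ref{res_lem}. Define
$$X:=Y\times_Z\widetilde Z.$$
This is a finite \'etale cover of $\widetilde Z$, so it is smooth and projective, and it inherits a free action of $\Z/\ell$.
The preimage of $U/\Gamma$ is dense in $X$ and isomorphic to $U/\gen{\alpha}$. Thus $X$ is a variety birational to
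$Y=B^\ell/\gen{\zeta}$, and so $X$ is unirational.

It remains to show that $X$ is simply connected. By Theorem~\ref{eke_thm}, the universal cover of $X$ is a projective variety $T$ with a free action of a
finite group $H$ of order $n$ prime to $p$, and $T/H=X$. Regard $k(T)$ and $k(A)$ as subfields of a separable closure of $k(X)=k(A)^{\gen{\alpha}}$.
Their compositum is a Galois extension of $k(A)$ of degree dividing $n$, and it is unramified over $U$.
Since $A\setminus U$ has codimension at least two, purity of the branch locus \cite[X.3.1]{SGA1} shows that the normalisation $A'$ of $A$
in the compositum is \'etale over $A$. By the theorem of Serre and Lang \cite[\S 18]{Mum70}, $A'$ is an abelian variety and $A'\to A$ is an isogeny.
Its degree divides $n$, so multiplication by $n$ on $A$ factors through $A'\to A$. Therefore the composite
$$A\xrightarrow{\ n\ }A\dashrightarrow X$$
factors through a dominant rational map $f:A\dashrightarrow T$.

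Since $n$ is prime to $p$, this composite is generically a Galois cover whose group $\Delta$ consists of the maps $a\mapsto\alpha^sa+v$ with $s\in\Z/\ell$ and $v\in A[n]$.
Galois theory gives a surjection $\theta:\Delta\to H$ with $f\delta=\theta(\delta)f$ for all $\delta\in\Delta$.
The group $\Delta$ is generated by the elements $\delta_v:a\mapsto\alpha a+v$. Each $\delta_v$ has a fixed point on $A$, because $1-\alpha$ is surjective.
By Lemma~\ref{down_lem}, $\theta(\delta_v)$ has a fixed point on $T$. As $H$ acts freely, $\theta(\delta_v)=1$. Hence $H$ is trivial, and we may take $X_\ell=X$.
\end{proof}

\begin{exam}
Take $\ell=2$. Then $B$ is an elliptic curve, $\zeta=-1$, and $X_2$ is birational to the Kummer surface of $B\times B$.
The involution $\gamma(b_0,b_1)=(b_0+c,-b_1+c)$ is the one used by Lieberman to construct Enriques surfaces (see \cite{MN84}),
and the unirationality of this Kummer surface is due to Shioda \cite{Shi77b}. So this case of Theorem~\ref{cyclic_thm} is classical,
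and Equation~\eqref{act_eq} is a generalisation of Lieberman's involution.
\end{exam}

\begin{exam}
Take $\ell=3$ and $p\equiv2\pmod3$. Then $B$ is again an elliptic curve and $X_3$ is a threefold birational to $B^3/\gen{\zeta}$.
Over the complex numbers, quotients of this kind appear in early constructions of Calabi--Yau threefolds; compare with \cite{SW85}.
For $\ell=3$ and $p\equiv1\pmod3$, the theorem gives a variety of dimension at most $9$.
For $\ell=7$ and $p=2$, we have $B=J$, the Jacobian of the genus three curve $x^2+x=y^7$, and $\dim X_7=21$.
\end{exam}

\section{Arbitrary Finite Groups}\label{group_sec}

We pass from subgroups of prime order to the whole group by the standard device of coinduction.

\begin{thm}\label{action_thm}
Every finite group $G$ acts on a simply connected smooth projective unirational variety of dimension less than $|G|^3/2$
in such a way that all point stabilisers are $p$-groups.
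\end{thm}

\begin{proof}
Let $\mathcal S$ be a set of representatives for the conjugacy classes of subgroups of $G$ whose order is a prime different from $p$.
For $H\in\mathcal S$ of order $\ell$, let $H$ act freely on $X_\ell$ and define
$$X_H:=\{\phi:G\to X_\ell\mid \phi(hg)=h\,\phi(g)\ \text{for all } h\in H,\ g\in G\},$$
with $G$ acting by $(g'\phi)(g)=\phi(gg')$. Evaluation at a set of coset representatives identifies $X_H$ with a product of $|G|/\ell$ copies of $X_\ell$.
Suppose $h\in H$ and $g^{-1}hg$ fixes $\phi$. Then $\phi(g)=\phi(g\,g^{-1}hg)=h\,\phi(g)$, and so $h=1$.
Thus every conjugate of $H$ acts freely on $X_H$.

Let $G$ act diagonally on $X:=\prod_{H\in\mathcal S}X_H$, where an empty product is a point. No element of prime order different from $p$ has a fixed point on $X$.
By Cauchy's theorem, every point stabiliser is a $p$-group. The variety $X$ is smooth, projective and unirational.
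It is simply connected, since the fundamental group of a product of projective varieties is the product of their fundamental groups \cite[X.1.7]{SGA1}.
Finally, distinct members of $\mathcal S$ intersect trivially, so $\sum_{H\in\mathcal S}(|H|-1)<|G|$. Therefore
$$\dim X\leq\sum_{H\in\mathcal S}\frac{|G|}{|H|}\cdot\frac{|H|^2(|H|-1)}{2}\leq\frac{|G|^2}{2}\sum_{H\in\mathcal S}(|H|-1)<\frac{|G|^3}{2},$$
as required.
\end{proof}

\begin{thm}\label{main_thm}
For a profinite group $G$, the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is finite of order prime to $p$;
\item[(ii)] $G$ is the fundamental group of a smooth projective unirational variety over $k$;
\item[(iii)] $G$ is the fundamental group of a smooth projective rationally chain connected variety over $k$.
\end{itemize}
When these conditions hold, the variety in (ii) can be chosen of any dimension greater than or equal to $|G|^3/2$, and also of some smaller dimension.
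\end{thm}

\begin{proof}
Clearly (ii) implies (iii), and (iii) implies (i) by Theorem~\ref{eke_thm}. Assume (i) and let $X$ be the variety given by Theorem~\ref{action_thm}.
Since $G$ has no non-trivial $p$-subgroups, the action is free. Hence $X/G$ is a smooth projective variety with universal cover $X$ and
fundamental group $G$. It is unirational because $X$ is. Taking the product with a projective space raises the dimension and preserves these properties.
\end{proof}

\begin{coro}\label{fixed_cor}
A finite group $G$ has a fixed point on every smooth projective unirational variety over $k$ on which it acts if and only if $G$ is a $p$-group.
\end{coro}

\begin{proof}
If $G$ is not a $p$-group, then Theorem~\ref{action_thm} gives an action with no fixed point.
The converse is a standard application of counting points over finite fields; compare with \cite{Ser09}.
Suppose a $p$-group $G$ acts on a smooth projective unirational variety $X$ with $X^G=\emptyset$.
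The variety, the action and a dominant rational map from an affine space are all defined over a finitely generated subring $R\subset k$.
After inverting an element of $R$, we may assume that every geometric fibre over $\Spec R$ is a smooth projective unirational variety with no $G$-fixed point.
Let $X_0$ be the fibre over a closed point, with residue field $\F_q$. By a theorem of Esnault \cite{Esn03}, the number of rational points of a smooth projective
geometrically rationally chain connected variety over $\F_q$ is congruent to $1$ modulo $q$.
Hence the $p$-group $G$ fixes an element of $X_0(\F_q)$, a contradiction.
\end{proof}

\begin{rem}
A smooth projective variety of dimension at least three has the same fundamental group as a smooth hyperplane section, but
the section of a unirational variety need not be unirational. Our method therefore does not determine which groups occur in a given
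small dimension, and in particular for surfaces.
\end{rem}

\section{Arbitrary Ground Fields}\label{field_sec}

In this section $F$ is any field of characteristic $p$, with separable closure $F^s$ and algebraic closure $\overline F$.
If $Z$ is a projective $F$-scheme such that $Z_{\overline F}$ is a variety, there is an exact sequence \cite[IX.6.1]{SGA1}
\begin{equation}\label{hom_eq}
1\longrightarrow\pi_1(Z_{\overline F})\longrightarrow\pi_1(Z)\longrightarrow\Gal(F^s/F)\longrightarrow1.
\end{equation}
When $Z_{\overline F}$ is smooth and unirational, Theorem~\ref{eke_thm} restricts the kernel. We show that this is the only restriction on the sequence.

\begin{thm}\label{field_thm}
Suppose $1\to G\to\Pi\to\Gal(F^s/F)\to1$ is an exact sequence of profinite groups, with $G$ finite of order prime to $p$.
Then it is isomorphic to the sequence \eqref{hom_eq} of a smooth projective $F$-scheme $Z$ such that $Z_{\overline F}$ is a unirational variety.
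\end{thm}

\begin{proof}
Choose an open normal subgroup $N\subseteq\Pi$ with $N\cap G=1$ and put $Q:=\Pi/N$. We regard $G$ as a normal subgroup of $Q$.
Let $F'\subseteq F^s$ be the fixed field of the image of $N$. Then $\Gal(F'/F)=Q/G$, and the natural map
$$\Pi\longrightarrow Q\times_{\Gal(F'/F)}\Gal(F^s/F)$$
is an isomorphism, since both groups are extensions of $\Gal(F^s/F)$ by $G$.

Apply Theorem~\ref{action_thm} to $Q$ over $\overline\F_p$. The resulting variety $X$ and the action are defined over a finite field $\F_q$.
Let $X_0$ be the Weil restriction of this model from $\F_q$ to $\F_p$ (see \cite[\S 7.6]{BLR90}).
Then $X_0$ is smooth and projective over $\F_p$ and carries an action of $Q$. Over $\overline\F_p$, it is the product of the conjugates of $X$, with the diagonal action.
Hence it is geometrically unirational and simply connected, and $G$ acts freely on it.
These properties persist over $\overline F$; for simple connectivity, see \cite[X.1.8]{SGA1}.

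Let $Q$ act diagonally on the $F$-scheme $X':=X_0\times_{\F_p}\Spec F'$. The scheme $X'\times_F\Spec\overline F$ is a disjoint union of copies of
$(X_0)_{\overline F}$, permuted simply transitively by $Q/G$, and $G$ acts freely on each copy.
Thus $Q$ acts freely, $Z:=X'/Q$ is smooth and projective over $F$, and $Z_{\overline F}=(X_0)_{\overline F}/G$ is a unirational variety.

Suppose $F''/F$ is a finite Galois extension containing $F'$. Then $(X_0)_{F''}\to Z$ is a connected \'etale cover of degree $|Q|\,[F'':F']$.
The group $Q\times_{\Gal(F'/F)}\Gal(F''/F)$ has the same order and acts faithfully on this cover, so it is the Galois group.
The limit of these covers is $(X_0)_{F^s}$, which is simply connected because $\overline F/F^s$ is purely inseparable.
Therefore $\pi_1(Z)\cong\Pi$, compatibly with the maps to $\Gal(F^s/F)$.
\end{proof}

By the theorem of de Jong and Starr \cite{dJS03}, a smooth projective separably rationally connected variety over $k(t)$ has a rational point.
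Theorem~\ref{action_thm} shows how far this fails for geometrically unirational varieties.

\begin{coro}
For every positive integer $n$ prime to $p$, there is a smooth projective scheme $V$ over $k(t)$, geometrically a simply connected unirational variety,
such that every closed point of $V$ has degree divisible by $n$.
\end{coro}

\begin{proof}
Identify $\Z/n$ with $\Gal(k(t^{1/n})/k(t))$. Let $X$ be the variety with a free action of $\Z/n$ given by Theorem~\ref{action_thm}, and let $V$ be the quotient of
$X\times_k\Spec k(t^{1/n})$ by the diagonal action. Then $V$ becomes isomorphic to $X$ over $k(t^{1/n})$.
A closed point of $V$ gives a zero-cycle of the same degree over $K:=k((t))$. So it is enough to show that $n$ divides $[L:K]$
whenever $L$ is a finite extension of $K$ with $V(L)\neq\emptyset$.

Put $L':=L(t^{1/n})$. An $L$-point of $V$ gives a morphism $\Spec L'\to X$ which is equivariant for $\Gal(L'/L)\subseteq\Z/n$.
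Since $X$ is projective, it extends equivariantly to the valuation ring of $L'$. The residue field of this ring is $k$, so the image of the closed point
is a point of $X$ fixed by $\Gal(L'/L)$. As the action is free, $L'=L$. Hence $L$ contains $K(t^{1/n})$, which has degree $n$ over $K$.
\end{proof}

\end{document}
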